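# On the zeros of automorphic $L$-functions of large level: the density exponent $8/3$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the $L$-functions of the weight two newforms of level $q$ have altogether $O(T^Aq^{8(1-\alpha)/3+\varepsilon})$ zeros of real part at least $\alpha$ and height at most $T$. This holds unconditionally and for every level. The theorem of Kowalski and Michel gives $3$ in place of $8/3$. The main step is a bound for the sixteenth moment of the family on the critical line.

## 1 Introduction

Density theorems are the usual substitute for the Riemann hypothesis in the study of the jacobian $J_0(q)$. Kowalski and Michel [KM] proved three of them. The one that governs the interior of the critical strip has the exponent found by Ingham for the zeta function. Our purpose is to lower this exponent for each individual level.

We keep the notation of [KM]. Thus $S_2(q)^+$ is the set of primitive forms $f(z)=\sum\lambda_f(m)m^{1/2}e(mz)$ of weight 2 for $\Gamma_0(q)$, and $L(f,s)=\sum\lambda_f(m)m^{-s}$. The number of zeros $\beta+i\gamma$ of $L(f,s)$ with $\beta\ge\alpha$ and $|\gamma|\le T$ is $N(f,\alpha,T)$. Theorem 1.1 of [KM] gives

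$$\sum_{f\in S_2(q)^+}N(f,\alpha,T)\ll T^Aq^{\frac{3(1-\alpha)}{2-\alpha}+\varepsilon},\tag{1}$$

even with a power of $\log q$ in place of $q^\varepsilon$. We save a power of $q$ whenever $7/8<\alpha<1$.

**Theorem 1.1** *There is an absolute constant $A$ such that, for all $q\ge1$, $T\ge1$, $\frac12\le\alpha\le1$ and $\varepsilon>0$,*

$$\sum_{f\in S_2(q)^+}N(f,\alpha,T)\ll_\varepsilon T^Aq^{a(\alpha)(1-\alpha)+\varepsilon},\qquad a(\alpha)=\begin{cases}3/(2-\alpha),&\frac12\le\alpha\le\frac78,\\ 9/(5\alpha-1),&\frac78\le\alpha\le\frac{53}{58},\\ 8/(5-2\alpha),&\frac{53}{58}\le\alpha\le1.\end{cases}$$

*In particular the sum is $\ll_\varepsilon T^Aq^{\frac83(1-\alpha)+\varepsilon}$ in the whole range.*

For Dirichlet characters, Ingham's exponent is improved near $\alpha=1$ by the Halász–Montgomery method [Mon]. Here that method meets the functions $L(f\times g,s)$, whose conductor for $q$ prime is about the square of the size of the family. Later work such as [BT, PT] extends density estimates to higher rank, but we know of no published improvement of the exponent in (1).

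One can, however, insert a bound $L(f,\frac12+it)\ll(1+|t|)^Aq^{\mu}$ into the argument of Ingham [In], which then gives $a(\alpha)=2+4\mu$. The value $\mu=5/24+\varepsilon$, proved at the central point in [BHKM], would lead to $17/6$. The Burgess value $3/16$ would lead to $11/4$. The exponent $8/3$ is what the Weyl bound $\mu=1/6$ would give, and that bound is unknown at prime level.

We use a high moment instead, in the spirit of Heath-Brown's twelfth moment [HB1]. Let $\mathcal P(X)$ be the set of primes $p\nmid q$ in $(X,2X]$. Call $f\in S_2(q)^+$ *regular* if

$$\sum_{p\in\mathcal P(X)}\lambda_f(p)^2\ge\tfrac12|\mathcal P(X)|\quad\text{for every power of two }X\in[q^{1/4},2q].\tag{2}$$

**Theorem 1.2** *There is an absolute constant $A$ such that, for all $q\ge1$, $t\in\mathbf R$ and $\varepsilon>0$,*

$$\sum_{\substack{f\in S_2(q)^+\\ f\ \mathrm{regular}}}|L(f,\tfrac12+it)|^{16}\ll_\varepsilon(1+|t|)^Aq^{3+\varepsilon}.$$

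*All but $O_\varepsilon(q^\varepsilon)$ of the forms in $S_2(q)^+$ without complex multiplication are regular.*

The proof starts from the amplified periods of Venkatesh [Ve] and Michel–Venkatesh [MV]. These exchange the level $q$ with the index $\ell$ of a Hecke operator, as in the reciprocity formula of Blomer and Khan [BK]. We combine this with two further steps.

First, we amplify all the large values at once. A trace inequality then calls for a mean square over $\ell$ of the error terms. Second, we estimate this mean square with no loss from the Ramanujan conjecture. As in [BHKM], the Hecke eigenvalues at $q$ are handled by Kuznetsov's formula. What remains is an eighth moment averaged over the level $\ell$, which we derive from Young's large sieve for rational numbers [Yo].

The natural conjecture is the density hypothesis $a(\alpha)=2$. We do not prove it for every level. The same tools do give more than this on average.

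**Theorem 1.3** *For $Q\ge1$, and with the notation of Theorem 1.1,*

$$\sum_{\substack{q\le Q\\ q\ \mathrm{squarefree}}}\ \sum_{f\in S_2(q)^+}N(f,\alpha,T)\ll_\varepsilon T^AQ^{\frac{10(1-\alpha)}{3-\alpha}+\varepsilon}.$$

This exponent was obtained for characters in [HB2]. It is smaller than $1+2(1-\alpha)$ when $\alpha>1/2$. So for fixed $\alpha>1/2$ and $T$, the density hypothesis holds at almost all squarefree levels, and at almost all prime levels.

**Remark.** — At an individual level we do not improve (1) for $\alpha\le7/8$. Because of the factor $q^\varepsilon$, our bounds also do not replace Theorems 1.2 and 1.3 of [KM] in the immediate neighbourhood of $\alpha=1$ and $\alpha=1/2$.

Section 2 collects standard facts, and Section 3 contains the large sieve with varying level. The moment of Theorem 1.2 is estimated in Section 4. The two density theorems follow in Sections 5 and 6.

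## 2 Preliminaries

The absolute constant $A$ and the small number $\varepsilon$ may change from line to line. Our estimates involve a height $T\ge1$ and, in Section 4, a smoothness parameter $B\ge2$. We write $U\lesssim V$ if $|U|\ll_\varepsilon(BT)^AD^\varepsilon V$, where $D$ is the product of the levels and lengths of summation that occur. We may assume that $q$ and $Q$ are large.

### 2.1 Hecke operators and newforms

Let $G=SL_2(\mathbf R)$, and identify the row vector $(c,d)$ with $ci+d\in\mathbf C$. If $g\in G$ has rows $g_1,g_2$, then $g\cdot i=g_1/g_2$. We use the Haar measure $dg=y^{-2}dx\,dy\,d\theta/2\pi$, where $g\cdot i=x+iy$ and $\theta=\arg g_2$. Let $\sigma_z$ be the element with $\sigma_z\cdot i=z$ and $\theta=0$.

A function $\phi$ on $G$ has *level* $n$ if it is left invariant under $\Gamma_0(n)$. We write $\int\phi$ for its mean value on $\Gamma_0(n)\backslash G$, and $\|\phi\|^2=\int|\phi|^2$. Put

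$$a_m=\operatorname{diag}(m^{1/2},m^{-1/2}),\qquad\phi^{[m]}(g)=\phi(a_mg),\qquad\iota(m)=m\prod_{p\mid m}(1+p^{-1}).$$

The function $\phi^{[m]}$ has level $mn$, and has the same mean and norm as $\phi$. The Hecke operators of level $n$ are

$$T_m\phi(g)=m^{-1/2}\sum_{\substack{ad=m\\(a,n)=1}}\ \sum_{b\bmod d}\phi\Big(m^{-1/2}\begin{pmatrix}a&b\\0&d\end{pmatrix}g\Big).$$

For $(m,n)=1$ they are self-adjoint. For such $m$, and $\phi,\phi'$ of level $n$,

$$\int\phi^{[m]}\phi'=\int(\mathcal A_m\phi)\,\phi',\qquad\mathcal A_m=\frac{\sqrt m}{\iota(m)}\sum_{d^2\mid m}\frac{\mu(d)}dT_{m/d^2}.\tag{3}$$

The space $L^2(\Gamma_0(n)\backslash G)$ is the sum of the constants, the continuous spectrum and the cuspidal spectrum. The operator $\mathcal A_m$ fixes the constants. The eigenvalues of Eisenstein series and the bound of Kim and Sarnak [KS] give

$$\|\mathcal A_m\|_{\rm cont}\ll m^{-1/2+\varepsilon},\qquad\|\mathcal A_m\|_{\rm cusp}\ll m^{-1/2+7/64+\varepsilon}.\tag{4}$$

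A *newform* $\varphi$ of level $n$ will mean one of the following:

- the function $\varphi_f(g)=g_2^{-2}f(g\cdot i)$ with $f\in S_2(n)^+$, in which case we put $\tau_\varphi=1$;
- a real Maass newform of weight 0, norm 1 and Laplace eigenvalue $\frac14+t_\varphi^2$, in which case we put $\tau_\varphi=1+|t_\varphi|$.

In both cases $T_m\varphi=\lambda_\varphi(m)\varphi$ for all $m$, the trace of $\varphi$ to any lower level vanishes, and $\|\varphi\|\ll n^\varepsilon$. Moreover

$$\varphi(\sigma_z)=\sum_{m\ge1}\frac{\lambda_\varphi(m)}{\sqrt m}W_\varphi(my)\big(e(mx)+\epsilon_\varphi e(-mx)\big).$$

In the first case $W_\varphi(y)=ye^{-2\pi y}$ and $\epsilon_\varphi=0$. In the second, $W_\varphi(y)=\rho_\varphi\sqrt yK_{it_\varphi}(2\pi y)$ and $\epsilon_\varphi=\pm1$, with $|\rho_\varphi|^2=(n\tau_\varphi)^{o(1)}\cosh\pi t_\varphi$ by [Iw, HL]. It follows that

$$\Big|\int_0^\infty W_\varphi(y)\,dy\Big|\gg n^{-\varepsilon},\qquad\int_0^\infty|W_\varphi(y)|\frac{dy}y\ll n^\varepsilon\tau_\varphi,\qquad W_\varphi(y)\ll n^\varepsilon e^{2\tau_\varphi-\pi y}\quad(y\ge1).\tag{5}$$

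The first bound comes from the Mellin transform of $K_{it}$. The second comes from the Mellin transform of $K_{it}^2$ at $1/2$ and at $2$, with Cauchy's inequality.

Finally, Kuznetsov's formula and Weil's bound give the following estimate for the Maass newforms $u$ of level $n$ (see [IK, Ch. 16] and [BHKM]):

$$\sum_{\tau_u\le T}\lambda_u(m)^2\ll(mnT)^\varepsilon\,T^2(n+\sqrt m),\qquad(m,n)=1.\tag{6}$$

### 2.2 The large sieve and products of eigenvalues

We say that a finite set $\mathcal F$ of newforms satisfies $\mathrm{LS}(C)$ if, for all $N$ and all complex numbers $c_m$,

$$\sum_{\varphi\in\mathcal F}\Big|\sum_{m\le N}c_m\lambda_\varphi(m)\Big|^2\lesssim(C+N)\sum_{m\le N}|c_m|^2.$$

The set $S_2(q)^+$ satisfies $\mathrm{LS}(q)$; see [DFI] or [KM, Prop. 2.1].

Let $\chi_\varphi$ be the principal character modulo the level of $\varphi$. A *Hecke sequence* is a sequence

$$b_\varphi(n)=\sum_{md^2=n}c(m,d)\chi_\varphi(d)\lambda_\varphi(m),$$

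where $c(m,d)\ll_\varepsilon(md)^\varepsilon$ does not depend on $\varphi$. By the Hecke relations, these sequences are stable under Dirichlet convolution. The coefficients of $L(\varphi,s)^{-1}$ form one, with $c(m,d)=\mu(m)\mu(md)^2$.

**Lemma 2.1** *Suppose that $\mathcal F$ satisfies $\mathrm{LS}(C)$.*

(i) *For every Hecke sequence, $\sum_{\varphi\in\mathcal F}|\sum_{n\le N}b_\varphi(n)|^2\lesssim(C+N)N$.*

(ii) *If the forms in $\mathcal F$ have level at most $Q$ and $\tau_\varphi\le T$, then for $|t|\le T$ and $k=2,4$,*

$$\sum_{\varphi\in\mathcal F}|L(\varphi,\tfrac12+it)|^{2k}\lesssim C+Q^{k/2}.$$

*Proof.* — For (i), apply $\mathrm{LS}(C)$ for each $d$, and then Minkowski's inequality to the sum over $d$.

For (ii), the approximate functional equation [IK, §5.2] gives, with $N_0=(Q^{1/2}T)^{1+\varepsilon}$,

$$L(\varphi,\tfrac12+it)\lesssim1+\int_{\mathbf R}\Big|\sum_{m\le N_0}\lambda_\varphi(m)m^{-1/2-\varepsilon-it-iv}\Big|e^{-|v|}dv.$$

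Split the sum dyadically and apply (i) to the $k$-th power of each piece. The term $1$ contributes $|\mathcal F|\lesssim C+1$. □

### 2.3 Regular forms

We prove the last assertion of Theorem 1.2 now. We use Corollary 1.2 of [PT]. Let $\mathcal S$ be a finite set of cuspidal representations of $GL_3$ over $\mathbf Q$, with trivial central character and analytic conductor at most $D$. Then for $|c_m|\le1$ and any fixed integer $k\ge1$,

$$\sum_{\pi\in\mathcal S}\Big|\sum_{m\le N}c_m\lambda_\pi(m)\Big|^2\ll(ND)^\varepsilon N\big(N|\mathcal S|^{1-1/k}+D^{3/k}|\mathcal S|\big).$$

If $f$ has no complex multiplication, then $\mathrm{Sym}^2f$ is cuspidal [GJ], of conductor $q^{O(1)}$. Its coefficient at $p\nmid q$ is $\lambda_f(p)^2-1$.

Let $\mathcal S$ consist of the symmetric squares of those $f$ that violate (2) for a given $X$. Take $c_m$ to be the indicator function of $\mathcal P(X)$, and choose $k$ with $D^{3/k}\le q^{1/8}$. We obtain

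$$|\mathcal S|\ll q^\varepsilon\big(|\mathcal S|^{1-1/k}+q^{-1/8}|\mathcal S|\big),$$

so $|\mathcal S|\ll q^\varepsilon$. By Ramakrishnan's appendix to [DK], two forms in $S_2(q)^+$ with the same symmetric square differ by a quadratic twist, necessarily unramified outside $q$. There are $O(q^\varepsilon)$ such twists and $O(\log q)$ values of $X$, which proves the assertion.

## 3 The large sieve with varying level

**Proposition 3.1** *The holomorphic newforms of squarefree level at most $Q$ satisfy $\mathrm{LS}(Q^2)$. So do the Maass newforms of squarefree level at most $Q$ with $\tau_\varphi\le T$.*

We deduce this from Theorem 1.3 of [Yo]. In dual form it states that

$$\sum_{\substack{(c,d)=1\\0<|cd|\le Y}}\Big|\sum_{r\le R}\ \sideset{}{^*}\sum_{\chi\bmod r}\beta_\chi\,\chi(c)\overline\chi(d)\Big|^2\ll(R^2+Y)^{1+\varepsilon}\sum_\chi|\beta_\chi|^2,\tag{7}$$

where the characters are primitive.

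For $n$ squarefree, give $\mathbf P^1(\mathbf Z/n)$ the uniform probability measure. Let $V_n=\bigotimes_{p\mid n}V_p$ be the space of functions whose sum over each fibre of $\mathbf P^1(\mathbf Z/n)\to\mathbf P^1(\mathbf Z/(n/p))$ vanishes, for every $p\mid n$.

**Lemma 3.2** *Let $v_n\in V_n$ be given for each squarefree $n\le Q$. Then*

$$\sum_{\substack{(c,d)=1\\|cd|\le Y}}\Big|\sum_{n\le Q}v_n(c:d)\Big|^2\ll(Q^2+Y)^{1+\varepsilon}\sum_{n\le Q}\|v_n\|^2.$$

*Proof.* — The terms with $cd=0$ are acceptable by Cauchy's inequality, since $|v_n(c:d)|^2\le\iota(n)\|v_n\|^2$.

Each $v\in V_p$ can be written uniquely as

$$v(c:d)=\beta_0+\beta_1\mathbf 1_{p\mid c}+\beta_2\mathbf 1_{p\mid d}+\sum_{\chi\ne\chi_0}\beta_\chi\chi(c)\overline\chi(d).$$

Since $v$ has mean zero, $\beta_0=-(v(0:1)+v(1:0))/(p-1)$. Hence

$$p|\beta_0|^2+p^{-1}(|\beta_1|^2+|\beta_2|^2)+\sum_\chi|\beta_\chi|^2\ll\|v\|^2,$$

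with an absolute constant. Taking tensor products, we get

$$v_n(c:d)=\sum_{n_0n_1n_2r=n}\ \sideset{}{^*}\sum_{\chi\bmod r}\beta(n_0,n_1,n_2,\chi)\mathbf 1_{n_1\mid c}\mathbf 1_{n_2\mid d}\,\chi(c)\overline\chi(d),\qquad\sum\frac{n_0}{n_1n_2}|\beta|^2\ll n^\varepsilon\|v_n\|^2.$$

For $cd\ne0$ we apply Cauchy's inequality in $n_0,n_1,n_2$, using

$$\sum_{n_0\le Q}\sum_{n_1\mid c}\sum_{n_2\mid d}n_0^{-1}\ll(QY)^\varepsilon.$$

For fixed $n_0,n_1,n_2$ we then apply (7) to the pairs $(c/n_1,d/n_2)$, with $Q/n_1n_2$ and $Y/n_1n_2$ in place of $R$ and $Y$. The total is $\ll(Q^2+Y)^{1+\varepsilon}\sum n_0(n_1n_2)^{-1}|\beta|^2$, as required. □

*Proof of Proposition 3.1.* — By duality it is enough to show that

$$\sum_{M\le m<2M}\Big|\sum_\varphi b_\varphi\lambda_\varphi(m)\Big|^2\lesssim Q^2+M\qquad\text{when }\sum_\varphi|b_\varphi|^2=1.$$

Put $F=\sum_\varphi b_\varphi(\int_0^\infty W_\varphi\,dy)^{-1}\varphi$, and write $F=\sum_nF_n$ according to the level. By (5), $\sum\|F_n\|^2\lesssim1$.

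Let $\mathcal D$ be the standard fundamental domain of $SL_2(\mathbf Z)$. For $\eta>0$,

$$\int_\eta^\infty\!\!\int_0^1|F(\sigma_z)|^2\frac{dx\,dy}{y^2}=\int_{\mathcal D}\ \sum_{\substack{\gamma\in\Gamma_\infty\backslash SL_2(\mathbf Z)\\ \operatorname{Im}\gamma z>\eta}}\Big|\sum_nF_n(\gamma\sigma_z)\Big|^2\frac{dx\,dy}{y^2}.$$

Let $(c,d)$ be the bottom row of $\gamma$. For $z\in\mathcal D$ we have $|cz+d|^2\ge|cd|(2|z|-1)\ge|cd|y$, so only $|cd|\le1/\eta$ occurs. The value $F_n(\gamma\sigma_z)$ depends only on $(c:d)\in\mathbf P^1(\mathbf Z/n)$. It defines an element of $V_n$, because the traces of $F_n$ to lower levels vanish. The square of the norm of this element has mean $\|F_n\|^2$ over $\mathcal D$. Lemma 3.2 therefore gives

$$\int_\eta^\infty\!\!\int_0^1|F(\sigma_z)|^2\frac{dx\,dy}{y^2}\lesssim(Q^2+\eta^{-1})^{1+\varepsilon}.\tag{8}$$

Let $c_m(y)$ be the $m$-th Fourier coefficient of $x\mapsto F(\sigma_z)$. Then

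$$\sum_\varphi b_\varphi\lambda_\varphi(m)=m^{3/2}\int_0^\infty c_m(y)\,dy.$$

By (5), the range $y>y_0/M$ is negligible for $y_0=10T\log^2(3QM)$. On the remaining range we use Cauchy's inequality, Parseval's formula, and (8) on dyadic intervals. The sum to be estimated is

$$\ll1+M^2y_0\int_0^{y_0/M}\!\!\int_0^1|F(\sigma_z)|^2dx\,dy\lesssim Q^2+M.\qquad\square$$

## 4 The moment of order 16

A function on $\mathbf C^*$ or $(\mathbf C^*)^2$ is *$B$-admissible* if:

- it is smooth, and even in each variable;
- it is supported where each variable has modulus in $[B^{-1},B]$;
- its derivatives of order $j$ are $O_j(B^{j+1})$, for all $j\ge0$.

We view a function $\Psi$ of two variables as a function of a real $2\times2$ matrix, through its rows.

### 4.1 Expression of the period

Let $\Psi$ be $B$-admissible and let $\varphi$ be a newform of level $n$. For $\kappa_1,\kappa_2>0$ put

$$P_\varphi(\kappa_1,\kappa_2)=\frac{\pi\iota(n)}{12\sqrt n}\int\varphi(g)\,\kappa_1\kappa_2\sum_{v_1,v_2\in\mathbf Z^2}\Psi(\kappa_1v_1g,\ \kappa_2v_2a_ng).$$

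Define $P^*_\varphi$ in the same way, with $v_1$ and $v_2$ primitive. The sums have moderate growth, so the integrals converge absolutely. Extracting common divisors gives

$$P_\varphi(\kappa_1,\kappa_2)=\sum_{d_1,d_2}\frac{P^*_\varphi(d_1\kappa_1,d_2\kappa_2)}{d_1d_2},\qquad P^*_\varphi(\kappa_1,\kappa_2)=\sum_{d_1,d_2}\frac{\mu(d_1)\mu(d_2)}{d_1d_2}P_\varphi(d_1\kappa_1,d_2\kappa_2).\tag{9}$$

The next lemma is an unfolding of Godement–Jacquet type.

**Lemma 4.1** *With $N=\sqrt n/(\kappa_1\kappa_2)$ and $\eta=\kappa_2/(\kappa_1\sqrt n)$, we have*

$$P_\varphi(\kappa_1,\kappa_2)=\sum_{m\ge1}\frac{\lambda_\varphi(m)}{\sqrt m}\,\frac mN\int_G\Psi\big(\sqrt{m/N}\,h\big)\varphi(a_\eta h)\,dh.$$

*In particular $P_\varphi$ and $P_\varphi^*$ vanish when $\kappa_1\kappa_2>B^2\sqrt n$.*

*Proof.* — Put $\Psi'(w_1,w_2)=\Psi(\kappa_1w_1,\kappa_2n^{-1/2}w_2)$. The sum over $v_1,v_2$ equals $\sum_\gamma\Psi'(\gamma g)$, taken over the integral matrices $\gamma$ whose bottom row $(c,d)$ has $n\mid c$.

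If $k>1$ divides $n$, the terms with $k\mid d$ form a function of level $n/k$, which is orthogonal to $\varphi$. By Möbius inversion we may therefore impose $(d,n)=1$. The bottom row is then $(0,r)\gamma'$, for a unique $r\ge1$ prime to $n$ and a unique $\gamma'\in\left(\begin{smallmatrix}1&\mathbf Z\\0&1\end{smallmatrix}\right)\backslash\Gamma_0(n)$.

We unfold the sum over $\gamma'$ and write $(a,b)$ for the top row. The terms with $a=0$ disappear because $\varphi$ is cuspidal, and $a$ and $-a$ contribute equally. The volume of $\Gamma_0(n)\backslash G$ is $\pi\iota(n)/6$. Unfolding once more, we get

$$P_\varphi=\frac{\kappa_1\kappa_2}{\sqrt n}\sum_{\substack{a,r\ge1\\(r,n)=1}}\ \sum_{b\bmod a}\int_G\varphi(g)\Psi'\Big(\begin{pmatrix}a&b\\0&r\end{pmatrix}g\Big)dg.$$

Put $m=ar$ and substitute $g=m^{-1/2}\left(\begin{smallmatrix}r&-b\\0&a\end{smallmatrix}\right)h$. The sum over $a,r,b$ with $m$ fixed becomes $\sqrt m\,T_m\varphi(h)$. Thus

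$$P_\varphi=\frac1N\sum_m\sqrt m\,\lambda_\varphi(m)\int_G\Psi'(\sqrt m\,h)\varphi(h)\,dh.$$

Replacing $h$ by $a_\eta h$ gives the formula. The last assertion follows because $|\det|\le B^2$ on the support of $\Psi$. □

### 4.2 Technical lemmas

**Lemma 4.2** *Let $u$ be a Maass newform of level $n$, let $\kappa_1,\kappa_2\ge1$, and fix $C\ge2$. Then*

$$P_u^*(\kappa_1,\kappa_2)\ll_{C,\varepsilon}B^{O_C(1)}n^\varepsilon\tau_u^{-C}\int_{\mathbf R}|L(u,\tfrac12+it)|^2(1+|t|)^{-C}dt.$$

*Proof.* — By (9) it is enough to treat $P_u$. The Casimir operator, applied to the sum over $v_1,v_2$, replaces $\Psi$ by a $B^{O(1)}$-admissible function. Integrating by parts repeatedly, we see that it suffices to prove the bound with $\tau_u$ in place of $\tau_u^{-C}$.

In Lemma 4.1 write $h\cdot i=re^{i\vartheta}$ and $x=m/(N\sin\vartheta)$. The rows of $\sqrt{m/N}\,h$ are then $\sqrt{xr}\,e^{i(\theta+\vartheta)}$ and $\sqrt{x/r}\,e^{i\theta}$. Let $V_\vartheta(x,r)$ be $x$ times the mean over $\theta$ of $\Psi$ at this point. Then

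$$P_u=\int_0^\pi\sum_m\frac{\lambda_u(m)}{\sqrt m}\int_0^\infty V_\vartheta\Big(\frac m{N\sin\vartheta},r\Big)u(\eta re^{i\vartheta})\frac{dr}r\,\frac{d\vartheta}{\sin\vartheta}.$$

The function $V_\vartheta$ is supported in $[B^{-2},B^2]^2$, and its derivatives are bounded by powers of $B$ uniformly in $\vartheta$. Only $\sin\vartheta\ge(B^2\sqrt n)^{-1}$ contributes, so the integral over $\vartheta$ costs a logarithm.

By Mellin inversion, write $V_\vartheta(x,r)$ as an integral of $x^{-s}r^w$. The sum over $m$ gives $(N\sin\vartheta)^sL(u,\frac12+s)$. The integral over $r$ is

$$(\eta\sin\vartheta)^{-w}L(u,\tfrac12+w)\int_0^\infty W_u(y)\big(e(y\cot\vartheta)+\epsilon_ue(-y\cot\vartheta)\big)y^w\frac{dy}y.$$

Move both contours to the imaginary axis. By (5) the last integral is then $\ll n^\varepsilon\tau_u$. The lemma follows from the rapid decay of the Mellin transform of $V_\vartheta$ and the inequality $2|ab|\le|a|^2+|b|^2$. □

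For a $B$-admissible $\psi$ on $\mathbf C^*$ and $\kappa\ge1$, consider the incomplete Eisenstein series $\kappa\sum_{v\text{ primitive}}\psi(\kappa vg)$. Let $E(\psi,\kappa)$ be this function minus its mean. It has level 1 and lies in the continuous spectrum.

**Lemma 4.3** *Let $\phi=E(\psi,\kappa)$ and $\phi'=E(\psi',\kappa')$. Then, for every $n\ge1$,*

$$\|\phi\|_\infty\lesssim\kappa,\qquad\|\phi\|\lesssim1,\qquad\|\phi\,\phi'^{[n]}\|^2\lesssim1+\kappa\kappa'n^{-1/2}.$$

*Proof.* — Let $\mathcal N_\kappa(g)$ be $\kappa^2$ times the number of primitive $v$ with $|vg|\le B/\kappa$. That number is $O(B^2)$, and $\int\mathcal N_\kappa\ll B^2$ by unfolding. Hence $|\phi|^2\lesssim1+\mathcal N_\kappa$ pointwise, which gives the first two bounds.

We also have $\|\mathcal N_\kappa\|\lesssim\kappa$, and $\mathcal N_\kappa$ is orthogonal to the cusp forms. So (3) and (4) give $\int\mathcal N_\kappa\mathcal N_{\kappa'}^{[n]}\lesssim1+\kappa\kappa'n^{-1/2}$. □

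### 4.3 The main sum

From now on $P_f=P_{\varphi_f}$ and $P_f^*=P^*_{\varphi_f}$ for $f\in S_2(q)^+$.

**Proposition 4.4** *Let $\mathcal R$ be a set of $R$ regular forms in $S_2(q)^+$, and let $X\in[q^{1/4},2q]$ be a power of two. If $\kappa_1,\kappa_2\ge1$ and $(\kappa_1\kappa_2)^2\le X$, then*

$$\sum_{f\in\mathcal R}|P_f^*(\kappa_1,\kappa_2)|^2\lesssim\frac{qR}X+X\sqrt{qR}.$$

*Proof.* — Expand $\Psi(w_1,w_2)$ in a Fourier series in $\log|w_i|$ and $\arg w_i$, and multiply by cutoffs in $|w_1|$ and $|w_2|$. The term with index $\mathbf k\in\mathbf Z^4$ is a coefficient $O_j(B^{O(j)}(1+|\mathbf k|)^{-j})$ times a product of two $(B(1+|\mathbf k|))^{O(1)}$-admissible functions. By Minkowski's inequality we may therefore assume that $\Psi=\psi_1\otimes\psi_2$, where each $\psi_i$ transforms by a character under rotations. Put

$$\phi_i=E(\psi_i,\kappa_i),\qquad\Phi=\phi_1\phi_2^{[q]},\qquad\nu_f=\Big|\int\Phi\varphi_f\Big|^2\|\varphi_f\|^{-2}.$$

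Subtracting the means does not change the period, since constants and incomplete Eisenstein series are orthogonal to cusp forms. Thus $|P_f^*|^2\lesssim q\nu_f$. Lemma 4.3 gives $\|\Phi\|\lesssim1$.

**Amplification.** For $p,p'\in\mathcal P(X)$ write

$$\int T_p\Phi\cdot\overline{T_{p'}\Phi}=\|\Phi\|^2\delta_{p,p'}+\mathcal E(p,p').$$

For any real vector $(x_p)$, Bessel's inequality gives

$$\sum_{f\in\mathcal R}\nu_f\Big(\sum_px_p\lambda_f(p)\Big)^2\le\Big\|\sum_px_pT_p\Phi\Big\|^2.$$

We sum this over an orthonormal basis of the span of the $R$ vectors $(\lambda_f(p))_p$. The orthogonal projection onto this span has Hilbert–Schmidt norm at most $\sqrt R$. Hence

$$\sum_{f\in\mathcal R}\nu_f\sum_p\lambda_f(p)^2\le R\|\Phi\|^2+\sqrt R\Big(\sum_{p,p'}|\mathcal E(p,p')|^2\Big)^{1/2}.\tag{11}$$

By the Hecke relations and (3), we have $\mathcal E(p,p')\lesssim X|I(pp')|+X^{-1}$, where $I(\ell)=\int\Phi^{[\ell]}\overline\Phi$. We shall prove that

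$$\sum_{p,p'}|I(pp')|^2\lesssim X^2/q.\tag{12}$$

Since $X^4\ge q$, the right side of (11) is then $\lesssim R+X^2\sqrt{R/q}$. The proposition follows from (2).

**Exchange of $q$ and $\ell$.** Let $\ell=pp'$ and $F_i=\overline{\phi_i}\,\phi_i^{[\ell]}$. These functions have level $\ell$ and are right invariant under $SO(2)$. Regrouping the four factors and using (3), we get

$$I(\ell)=\int F_1F_2^{[q]}=\int F_1\cdot\mathcal A_qF_2.$$

Since $\kappa_i^2\le X$, Lemma 4.3 gives $\|F_i\|\lesssim1$. We decompose $F_1$ and $F_2$ spectrally on $\Gamma_0(\ell)\backslash\mathbf H$.

By (3) and (4), $\int F_i\lesssim X^{-1}$. The constants therefore contribute $\lesssim X^{-2}\le q^{-1/2}$ to $I(\ell)$. The continuous spectrum contributes $\lesssim q^{-1/2}$. Both are acceptable in (12).

If $p=p'$, the cusp forms contribute $\lesssim q^{-1/2+7/64}$. These terms add $\lesssim Xq^{-1+7/32}\le X^2/q$ to (12). We now assume that $p\ne p'$.

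**The old forms.** Let $h$ be a cuspidal function of level $p$. By (3),

$$\int F_ih=\int(\mathcal A_{p'}\phi_i)^{[p]}\,\overline{\phi_i}\,h,\qquad\int F_ih^{[p']}=\int\phi_i^{[p]}\,h\,\mathcal A_{p'}\overline{\phi_i}.$$

By (4) and Lemma 4.3, both integrals are $\lesssim\kappa_iX^{-1/2}\|h\|$. The same holds with $p$ and $p'$ exchanged.

The old space is spanned by the functions $u^{[d']}$, where $u$ is a Maass newform of level $d<\ell$ and $dd'\mid\ell$. For fixed $(d,d')$ they form an orthonormal system in one of the four spaces just considered. Distinct newforms $u$ give orthogonal functions. For fixed $u$, their Gram matrix has size at most 4 and equals $\mathrm{Id}+O(X^{-1/4})$, by (3) and (4).

It follows that the old part of $F_i$ has norm $\lesssim\kappa_iX^{-1/2}$. The contribution of the old forms to $I(\ell)$ is therefore

$$\lesssim q^{-1/2+7/64}\kappa_1\kappa_2X^{-1}\le q^{-1/2+7/64}X^{-1/2}\le q^{-1/2}.$$

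**The new forms.** Let $I'(\ell)$ be their contribution. The eigenvalue of $\mathcal A_q$ on a newform $u$ is at most $q^{-1/2}\sum_{d\mid q}|\lambda_u(d)|$ in modulus. Cauchy's inequality gives

$$|I'(\ell)|^2\lesssim\frac1q\Big(\sum_{d\mid q}\sum_u\tau_u^{-4}\lambda_u(d)^2\Big)\Big(\sum_u\tau_u^4\Big|\int F_1u\Big|^2\Big|\int F_2u\Big|^2\Big).$$

By (6), the first bracket is $\lesssim\ell+\sqrt q\ll X^2$.

Next, $|\int F_iu|\ll X^{-1}|P_u^*(\kappa_i,\kappa_i)|$, the period being formed with $\overline{\psi_i}\otimes\psi_i$. By Lemma 4.2 and Hölder's inequality, the second bracket is

$$\lesssim X^{-4}\sum_u\tau_u^{-C}\int_{\mathbf R}|L(u,\tfrac12+it)|^8(1+|t|)^{-C}dt,$$

for a large absolute constant $C$. We sum this over the squarefree levels $\ell\le4X^2$, splitting $\max(\tau_u,|t|)$ dyadically. By Proposition 3.1 and Lemma 2.1 (ii) with $k=4$, the result is $\lesssim X^{-4}\cdot X^4=1$.

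Hence $\sum_\ell|I'(\ell)|^2\lesssim X^2/q$, which completes the proof of (12). □

### 4.4 Proof of Theorem 1.2

The coefficients are real, so we may take $t\ge0$. Put $T=1+t$. If $T>q$ the convexity bound suffices, so we assume that $T\le q$. Let

$$z_0=ie^{i(\pi/2-1/T)},\qquad H_f(\eta)=\eta f(\eta z_0),\qquad\mathcal M=\sup_{\eta>0}\sum_{f\text{ regular}}|H_f(\eta)|^{16}<\infty.$$

Note that $|z_0|=1$ and $\operatorname{Im}z_0\asymp1/T$. The Fricke involution gives $|H_f(1/q\eta)|=|H_f(\eta)|$. We also have

$$\int_0^\infty H_f(\eta)\eta^{it}\frac{d\eta}\eta=\Gamma(1+it)(-2\pi iz_0)^{-1-it}L(f,\tfrac12+it),$$

and the factor in front of $L$ is $\gg1$ in modulus. Thus

$$L(f,\tfrac12+it)\ll T+\int_{q^{-1/2}}^T|H_f(\eta)|\frac{d\eta}\eta,$$

and it is enough to prove that $\mathcal M\lesssim q^3$.

**Reduction to periods.** Let $\xi$ be a smooth bump function of integral 1, radial about $z_0$ and supported in the disc of radius $\frac12\operatorname{Im}z_0$. For $w\in C_c^\infty(0,\infty)$ define

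$$\Psi_w(\sqrt x\,h)=w(x)\,h_2^2\,(\operatorname{Im}h\cdot i)^2\,\xi(h\cdot i)\qquad(x>0,\ h\in G),$$

and extend $\Psi_w$ so that it is even in each row. By Lemma 4.1 and the mean value property of $f$, the corresponding period is

$$P_f(\kappa_1,\kappa_2)=H_f(\eta)\sum_m\frac{\lambda_f(m)}{\sqrt m}\,\frac mN\,w\Big(\frac mN\Big),\tag{13}$$

with $N$ and $\eta$ as in that lemma.

Let $\eta\ge q^{-1/2}$, and choose a smooth partition of unity $\sum_{j\in\mathbf Z}U(2^{-j}x)=1$ with $U$ supported in $[1/2,2]$. Insert $U(2^{-j}m\eta)$ into the series

$$H_f(\eta)=\sum_m\frac{\lambda_f(m)}{\sqrt m}\,m\eta\,e(m\eta z_0).$$

The terms with $2^j<\eta/2$ are empty, and those with $2^j>T\log^2q$ are negligible. Each of the $O(\log q)$ other terms, multiplied by $H_f(\eta)$, has the form (13):

- for $j\ge0$, take $w(x)=U(2^{-j}x)e(xz_0)$ and $(\kappa_1,\kappa_2)=(1,\eta\sqrt q)$;
- for $j<0$, take $w(x)=2^jU(x)e(2^jxz_0)$ and $(\kappa_1,\kappa_2)=2^{-j/2}(1,\eta\sqrt q)$.

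In each case $\kappa_1,\kappa_2\ge1$, and $\Psi_w$ is $B$-admissible with $B=(T\log q)^A$. By (9) and Minkowski's inequality,

$$\mathcal M\lesssim q+\sup\sum_{f\text{ regular}}|P_f^*(\kappa_1,\kappa_2)|^8,\tag{14}$$

where the supremum is over these $w$ and over all $\kappa_1,\kappa_2\ge1$.

**Large values.** Fix such $w,\kappa_1,\kappa_2$, and let $N=\sqrt q/(\kappa_1\kappa_2)$. Put $\Delta=T^{A_1}q^{\varepsilon_1}$, where $\varepsilon_1>0$ is arbitrarily small and $A_1$ is a large absolute constant. The implied factors below do not depend on $\Delta$.

The forms with $|P_f^*|\le\Delta$ contribute $\ll q\Delta^8$ to (14).

Next, (9), (13), Deligne's bound and Minkowski's inequality give $\sum_{f\text{ regular}}|P_f^*|^{16}\lesssim N^8\mathcal M$. The forms with $|P_f^*|>\Delta N$ therefore contribute $\lesssim\Delta^{-8}\mathcal M$.

It remains to treat the $R$ regular forms with $W<|P_f^*|\le2W$, for each of the $O(\log q)$ dyadic values $W\in[\Delta,\Delta N]$. Let $X$ be the least power of two that is at least $\max(\Delta^2q/W^2,\,q^{1/4})$. Then $X\le2q$ and $X\ge q/N^2=(\kappa_1\kappa_2)^2$. Proposition 4.4 gives

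$$RW^2\lesssim\Delta^{-2}RW^2+X\sqrt{qR}.$$

By the choice of $\Delta$, the first term on the right can be absorbed in the left side. Thus $RW^4\lesssim qX^2$.

If $X\asymp\Delta^2q/W^2$, this says that $RW^8\lesssim\Delta^4q^3$. If $X\asymp q^{1/4}$, it gives $RW^8\le(RW^4)^2\lesssim q^3$.

Altogether, (14) becomes $\mathcal M\lesssim\Delta^8q^3+\Delta^{-8}\mathcal M$. The last term can again be absorbed, and the theorem follows. □

## 5 The first density theorem

A form of level at most $Q$ has $O(T\log QT)$ zeros of height at most $T$. We therefore only need to count the forms that have a zero with $\beta\ge\alpha$ and $|\gamma|\le T$. We call such forms *bad*.

The trivial bound allows us to assume that $T\le Q$ and $\delta:=\alpha-\frac12\ge\varepsilon$. In Theorem 1.1, $Q=q$. Put

$$\mathcal L_f=\int_{\mathbf R}|L(f,\tfrac12+it)|e^{-|t|/T}dt.$$

### 5.1 Zero-detecting polynomials

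We use the classical detector [Mon], with a short mollifier, and raise it to a suitable power.

**Lemma 5.1** *Let $k\ge2$ be fixed and $2\le Y\le Q^{O(1)}$, and put $Z=Y^k$. Let $\mathcal F$ be a set of bad forms of level at most $Q$ that satisfies $\mathrm{LS}(C)$. If $\mathcal L_f\le Y^\delta Q^{-2\varepsilon}$ for all $f\in\mathcal F$, then*

$$|\mathcal F|\lesssim Z^{1-2\delta}+CZ^{-2\delta k/(k+1)}.$$

*Proof.* — Let $M(f,s)$ be the Dirichlet series $L(f,s)^{-1}$ truncated at $Q^\varepsilon$. Then

$$L(f,s)M(f,s)=1+\sum_{n>Q^\varepsilon}b_f(n)n^{-s},$$

where $b_f$ is a Hecke sequence. At a zero $\rho=\beta+i\gamma$,

$$e^{-1/Y}+\sum_{n>Q^\varepsilon}b_f(n)n^{-\rho}e^{-n/Y}=\frac1{2\pi i}\int_{(1/2-\beta)}L(f,\rho+s)M(f,\rho+s)\Gamma(s)Y^sds.$$

The right side is $\ll Q^\varepsilon Y^{-\delta}\mathcal L_f=o(1)$. Hence, for one of $O(\log Q)$ dyadic values $N\in[Q^\varepsilon,Y\log^2Q]$,

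$$\Big|\sum_{N<n\le2N}b_f(n)e^{-n/Y}n^{-\rho}\Big|\gg\frac1{\log Q}.$$

Fix $N$, and let $j$ be the largest integer with $K:=N^j\le Z\log^{2k}Q$. Then $k\le j\ll_\varepsilon1$ and $K\ge Z^{k/(k+1)}$.

The $j$-th power of the last sum is $\sum b'_f(n)n^{-\rho}$, where $b'_f$ is a Hecke sequence supported on $(K,2^jK]$. Let $S_f(x)=\sum_{n\le x}b'_f(n)$. Partial summation gives

$$K^\alpha(\log Q)^{-j}\ll|S_f(2^jK)|+T\int_K^{2^jK}|S_f(x)|\frac{dx}x.$$

We square, sum over $f$ and apply Lemma 2.1 (i). The number of forms attached to $N$ is $\lesssim(C+K)K^{-2\delta}$, and the lemma follows. □

### 5.2 Counting the zeros

Take $k=3$, $C=q$ and $Z=Y^3=q^{a/2}$, with $a=a(\alpha)$. Then $Z^{1-2\delta}=q^{a(1-\alpha)}$ is the desired bound.

By Lemma 5.1, the number of bad forms with $\mathcal L_f\le Y^\delta q^{-2\varepsilon}$ is $\lesssim Z^{1-2\delta}+qZ^{-3\delta/2}$. This is acceptable because $a\ge8/(5-2\alpha)$ in all three ranges.

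Consider now the forms with $\mathcal L_f>Y^\delta q^{-2\varepsilon}$. By Hölder's inequality and Lemma 2.1 (ii) with $k=2$, their number is $\lesssim qZ^{-4\delta/3}$. This is acceptable when $a\ge3/(2-\alpha)$, which settles the range $\alpha\le7/8$.

Let $\alpha\ge7/8$. By Theorem 1.2, the number of such forms without complex multiplication is $\lesssim1+q^3Z^{-16\delta/3}$. This is acceptable because $a\ge9/(5\alpha-1)$.

### 5.3 Forms with complex multiplication

These do not occur when $q$ is squarefree. In general we must still count the bad ones for $\alpha\ge7/8$.

Such a form has $\lambda_f(m)=\sum_{N\mathfrak a=m}\psi_f(\mathfrak a)$. Here $\psi_f$ is a unitary Hecke character of an imaginary quadratic field of discriminant $-D$, with infinity type $z/|z|$ and conductor $\mathfrak f$, and $D\,N\mathfrak f=q$. There are $O(q^\varepsilon)$ pairs $(D,\mathfrak f)$. Fix one, and let $\mathcal F$ be the set of bad forms attached to it.

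For distinct $f,f'\in\mathcal F$, the product $\psi_f\overline{\psi_{f'}}$ is a non-principal ray class character modulo $\mathfrak f$. Mellin inversion and the convexity bound on $\operatorname{Re}s=\varepsilon$ give

$$\sum_{\mathfrak a}\psi_f\overline{\psi_{f'}}(\mathfrak a)e^{-N\mathfrak a/N}\lesssim\sqrt q.$$

For $f=f'$ the same sum is $\lesssim N$. By duality, $\mathcal F$ satisfies $\mathrm{LS}(|\mathcal F|\sqrt q)$.

Apply Lemma 5.1 with $k=2$ and $Y^\delta=q^{1/4+3\varepsilon}T^{A_2}$, where $A_2$ is a large absolute constant. The condition on $\mathcal L_f$ holds by convexity. We obtain

$$|\mathcal F|\lesssim Y^{2(1-2\delta)}+|\mathcal F|\,q^{-1/6}T^{-8A_2/3}.$$

The last term can be absorbed, so $|\mathcal F|\lesssim q^{2(1-\alpha)/(2\alpha-1)}$. For $\alpha\ge7/8$ we have $2/(2\alpha-1)\le9/(5\alpha-1)\le a(\alpha)$. This completes the proof of Theorem 1.1. □

**Remark.** — As $\alpha\to1$, the exponent $8/3$ comes from detecting polynomials of length slightly below $q^{1/3}$. Their cubes are too short for the large sieve, and their fourth powers have length about $q^{4/3}$. To go further by this route one would need cancellation in $\sum_{m\le N}\lambda_f(m)$ for $N$ below $q^{1/3}$, which the Weyl bound just fails to give.

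## 6 The second density theorem

We now consider all the forms of squarefree level at most $Q$. By Proposition 3.1 they satisfy $\mathrm{LS}(Q^2)$. Take $k=5$ and $Z=Y^5=Q^{10/(5-2\delta)}$.

By Lemma 5.1, the number of bad forms with $\mathcal L_f\le Y^\delta Q^{-2\varepsilon}$ is $\lesssim Z^{1-2\delta}+Q^2Z^{-5\delta/3}$. By Lemma 2.1 (ii) with $k=4$, the number of forms with larger $\mathcal L_f$ is $\lesssim Q^2Z^{-8\delta/5}$. Since

$$Q^2Z^{-5\delta/3}\le Q^2Z^{-8\delta/5}=Z^{1-2\delta}=Q^{10(1-\alpha)/(3-\alpha)},$$

Theorem 1.3 follows. □
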